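# The Erdős–Gyárfás conjecture for graphs of large girth, and cycle lengths in 3-connected graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of average degree at least 3 and sufficiently large girth has a cycle whose length is a power of two. The constant 3 is best possible. For minimum degree 3 we obtain all even cycle lengths in an interval $[\log^{200}\ell,\ell]$, with $\ell$ exponential in the girth. We obtain such an interval also in 3-connected expanders of bounded degree. Finally, every 3-connected graph of bounded degree has polynomially many cycle lengths in arithmetic progression with difference 2.

## 1. Introduction

Graphs are finite and simple, and logarithms are to base 2. For a vertex set $S$, let $\partial S$ be the set of vertices **in** $S$ that have a neighbour outside $S$.

### Previous results

Erdős and Gyárfás [4] conjectured that every graph of minimum degree at least 3 has a cycle whose length is a power of two. Liu and Montgomery [13] proved that sufficiently large average degree forces all even cycle lengths in some long interval $[\log^8\ell,\ell]$, and hence a power of two. At minimum degree 3, the conjecture is known only for special classes, such as 3-connected cubic planar graphs [10], and for small graphs [3]. See [8] for a recent account.

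Much less is known in general about cycle lengths when the degrees are small.

- Minimum degree 3 forces two cycle lengths differing by 1 or 2 [2]. A 3-connected graph on at least six vertices has two consecutive even cycle lengths [7].
- Thomassen [20] showed that minimum degree 3 and girth $2^{O(k^2)}$ force cycles of all even lengths modulo $k$.
- In a graph of girth $g$, average degree 8 forces $g/2-1$ consecutive even cycle lengths [21]. Average degree $192(d+1)$ forces $d^{\lfloor (g-1)/2\rfloor}$ of them [19].
- Lyngsie and Merker [15] showed that, for odd $k$, every 3-connected cubic graph on at least $3\cdot2^{2^{10^6k^{16}}}$ vertices has cycles of all lengths modulo $k$. They suggested that this might extend to $d$-regular graphs.
- Expanders have linearly many cycle lengths [6]. Martinsson and Steiner [16] asked whether large 3-connected expanders have cycles of all lengths modulo each fixed odd $k$.

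### New results

**Theorem 1.** There is $g_0$ such that every graph of minimum degree $d\ge3$ and girth $g\ge g_0$ has cycles of all even lengths in $[\log^{200}\ell,\ell]$, for some $\ell\ge(d-1)^{(1/2-o(1))g}$. Here $o(1)\to0$ as $g\to\infty$.

The exponent matches that of the Moore bound. It follows that girth $(2+o(1))\log k$ suffices in Thomassen's theorem. This is optimal up to a constant factor, since there are cubic graphs of girth $\Omega(\log k)$ on fewer than $k$ vertices.

**Theorem 2.** For every integer $s\ge1$ there are $g_0,c>0$ with the following property. If $G$ has average degree at least $2+2/s$ and girth $g\ge g_0$, then for some $t\in\{1,\dots,s\}$ and $\ell\ge2^{cg}$, it has cycles of all lengths divisible by $2t$ in $[\log^{200}\ell,\ell]$.

The case $s=2$ gives our main consequence.

**Corollary.** Every graph of average degree at least 3 and sufficiently large girth has a cycle whose length is a power of two.

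These degree thresholds are sharp. Take a $d$-regular bipartite graph of large girth and replace each edge by a path of length $s+1$. All cycle lengths become multiples of $2(s+1)$, while the average degree tends to $2+2/s$ as $d\to\infty$.

In 3-connected graphs of bounded degree, expansion of small sets can replace the girth condition.

**Theorem 3.** Let $n_1$ be sufficiently large in terms of $\Delta$ and $\varepsilon\in(0,1)$. Let $G$ be 3-connected with maximum degree at most $\Delta$, and suppose $|\partial S|>\varepsilon|S|$ whenever $0<|S|<n_1$. Then $G$ has cycles of all even lengths in $[\log^{200}\ell,\ell]$ for some $\ell\ge n_1^{1-o(1)}$.

In particular, all large 3-connected expanders of bounded degree satisfy the Erdős–Gyárfás conjecture. Our last theorem assumes neither girth nor expansion.

**Theorem 4.** For every $\Delta$ there is $c>0$ such that every 3-connected graph with maximum degree at most $\Delta$ and circumference $L$ has at least $cL^{1/100}$ cycle lengths forming an arithmetic progression with difference 2.

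Such a graph on $n$ vertices has $L\ge n^{c'}$ for some $c'=c'(\Delta)>0$ [11], and $L=\Omega(n^{0.8})$ if it is cubic [14]. So for odd $k$, all residues modulo $k$ occur once $n$ exceeds a polynomial in $k$. For cubic graphs, $O(k^{125})$ vertices suffice. This proves the extension suggested in [15] and answers the question of [16] for bounded degree.

The full Erdős–Gyárfás conjecture remains open, and we do not compute $g_0$. Theorem 4 does not control the parity of the progression.

### Method and tools

The starting point is a four-path identity behind the $\theta$-necklaces of [15]. A subset-sum argument turns it into exact changes of length. We extract an expander in the manner of Komlós and Szemerédi [12], but using the vertex boundary, so that almost all vertices keep their full degree. A bounded number of gadgets then come from the girth. All the others come from expansion alone, and are allowed to become slowly less precise.

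"Disjoint" means vertex-disjoint. An $A$–$B$ path meets $A$ only in its first vertex and $B$ only in its last. A *$K_h$-model* consists of $h$ disjoint, connected, pairwise adjacent vertex sets, its *branch sets*.

We use Menger's theorem, the Erdős–Szekeres theorem on monotone subsequences, and the following results.

- **Moore bound** [1]. A graph of average degree $d\ge2$ and girth $g$ has at least $(d-1)^{\lfloor(g-1)/2\rfloor}$ vertices.
- **Erdős–Ginzburg–Ziv** [5]. Among any $2q-1$ integers, some $q$ have sum divisible by $q$.
- **Plotkin–Rao–Smith** [17]. For all positive integers $l,h$, an $n$-vertex graph has either a $K_h$-model with branch sets of radius $O(l\log n)$, or a set of $O(n/l+lh^2\log n)$ vertices whose deletion leaves components of order at most $2n/3$.
- **Robertson–Seymour** [18, §5]; see also [9, §6.1]. Let $Z$ be a vertex set in a graph with a $K_h$-model, where $h\ge3|Z|/2$. Suppose no set $X$ of fewer than $|Z|$ vertices separates $Z$ from a branch set disjoint from $X$. Then there is a $K_{|Z|}$-model with exactly one vertex of $Z$ in each branch set.

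## 2. Sums of path lengths

For an integer $r\ge1$, an *$r$-set* is a finite set of integers containing elements $a,b,c,d$, not necessarily distinct, with
$$a+b-c-d=2r.$$

A *ladder* consists of two disjoint paths, its *rails*, and disjoint paths between them, its *rungs*, whose ends occur in the same order on both rails.

Consider three consecutive rungs, with ends $u_1,u_2,u_3$ on the first rail, and let $r$ be the length of the middle rung. Let $\ell_0$ be the distance from $u_1$ to $u_3$ along the first rail. Let $\ell_{ij}$ be the length of the $u_1$–$u_3$ path that crosses by rung $i$ and returns by rung $j$. Then
$$\ell_{12}+\ell_{23}-\ell_{13}-\ell_0=2r,$$
so these four lengths form an $r$-set. We call this part of the ladder a *switch*.

**Lemma 5.** Let $L\ge2$ and $m\ge3\log L$. If $A_i\subseteq[0,L]$ is an $r_i$-set for $1\le i\le m$, then $A_1+\dots+A_m$ contains two numbers differing by $2r_j$ for some $j$.

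*Proof.* Let $a_i,b_i,c_i,d_i\in A_i$ be as in the definition, and put $x_i=a_i-c_i$. The set $A_i-A_i$ contains $0$, $\pm x_i$ and $d_i-b_i=x_i-2r_i$.

Since $2^m>mL+1$, two subset sums of the $x_i$ coincide. Thus $\sum\epsilon_ix_i=0$, with all $\epsilon_i\in\{0,\pm1\}$ and some $\epsilon_j=1$. Replacing $x_j$ by $x_j-2r_j$ shows that $-2r_j\in\sum(A_i-A_i)$. ∎

The next lemma uses a stabiliser argument of the kind used in [16].

**Lemma 6.** Let $A_i$ be an $r_i$-set for $1\le i\le m$. Suppose that for each $i$, either $r_i=t$ or $2r_i<i$. Then for every $q\le m$, the image of $A_1+\dots+A_m$ in $\mathbb Z_q$ is invariant under adding $2t$.

*Proof.* Let its stabiliser be $d\mathbb Z_q$, where $d\mid q$. In $\mathbb Z_d$ the sum has trivial stabiliser, and hence so does every partial sum. So adding an $A_i$ that is not constant modulo $d$ strictly enlarges the partial sum in $\mathbb Z_d$.

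Suppose $d\nmid2t$. Then $d\nmid2r_i$ for every $i\le d$, so none of $A_1,\dots,A_d$ is constant modulo $d$. Their sum then has more than $d$ residues, which is impossible. ∎

## 3. Cycles of prescribed length in expanders

An $n$-vertex graph is a *$\kappa$-expander* if
$$|\partial A|\ge\frac{\kappa|A|}{\log^2(2|A|)}\qquad\text{whenever }1\le|A|\le 3n/4.\tag{1}$$
The right side is increasing for $|A|\ge4$.

A *$p$-frame* consists of a path of positive length, its *rung*, and four *legs*. The legs are paths on $p$ vertices, disjoint from each other and from the rung. Their first vertices are called *ports*. Two ports are adjacent to one end of the rung, and the other two to the other end.

We often find frames as follows.

> **Comb observation.** Suppose four disjoint paths of length $p$ meet a path $P$ only in their first vertices $x_1,x_2,x_3,x_4$, in this order. Then these paths together with $x_1Px_4$ contain a $p$-frame with rung $x_2Px_3$.

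**Proposition 7.** For all $\kappa>0$ and $s\ge1$ there are $m_0,n_0$ with the following property. Let $H$ be a $\kappa$-expander on $n\ge n_0$ vertices. Suppose it contains $m_0$ disjoint $m_0^4$-frames whose rungs have a common length $t\le s$. Then $H$ has a cycle of every length divisible by $2t$ in
$$\big[\log^{150}n,\; n\,2^{-(\log\log n)^7}\big].$$

For the rest of this section, $m_0$ is large in terms of $\kappa$ and $s$, and $n$ is large in terms of all three. Put $\lambda=\lceil\log n\rceil$. By (1),
$$|\partial A|\ge|A|/\lambda^3\qquad\text{whenever }|A|\le3n/4.\tag{2}$$

### 3.1 Two lemmas

The first lemma is standard; compare [12, 13].

**Lemma 8.**

(a) If $|A|,|B|\ge\lambda^4(|W|+1)$, then $H-W$ has an $A$–$B$ path on at most $\lambda^5$ vertices.

(b) If $|W|\le n/\lambda^5$ and $1\le M\le n/2$, then $H-W$ contains a rooted tree with $M$ vertices and depth at most $\lambda^6$.

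*Proof.* (a) Let $A_i$ be the ball of radius $i$ about $A\setminus W$ in $H-W$. Then $\partial(A_{i+1}\cup W)\subseteq W\cup(A_{i+1}\setminus A_i)$. As long as $|A_{i+1}|\le n/2$, (2) gives
$$|A_{i+1}|-|A_i|\ge|A_i|/\lambda^3-|W|\ge|A_i|/(2\lambda^3).$$
So the ball of radius $2\lambda^4$ has more than $n/2$ vertices. The same holds for $B$, and the two balls meet.

(b) Suppose a ball of radius $r$ about some set in $H-W$ has more than $n/2$ vertices. Split the set into two nearly equal halves. The ball about one half has more than $n/4$ vertices, and so has more than $n/2$ at radius $r+2\lambda^4$. Starting from $V(H)\setminus W$, we reach a single vertex after at most $\lambda$ halvings. Take a breadth-first tree from this vertex and delete leaves until $M$ vertices remain. ∎

**Lemma 9.** Let $W,S$ be disjoint vertex sets with $|W|+(p+1)|S|\le\sqrt n$. Suppose $|\partial A\setminus W|\ge k\ge1$ whenever $W\cup S\subseteq A$ and $|A|\le n/2$. Then $H-W$ has $k$ disjoint paths of length $p$, each meeting $S$ exactly in its first vertex.

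*Proof.* Increase $k$ until equality holds for some $A$. We still have $k\le|S|$. We maintain sets $F\subseteq A$ and $T\subseteq A\setminus F$ such that $\partial A\setminus F\subseteq T$ and
$$\min\{|\partial A'\setminus F| : A\subseteq A',\ |A'|\le n/2\}=k.\tag{3}$$
Initially $(F,A,T)=(W,W\cup S,S)$.

In each round, let $A_1$ be a maximal set attaining the minimum, and put $T_1=\partial A_1\setminus F$. We claim that $H'=H[T\cup(A_1\setminus A)]$ has $k$ disjoint $T$–$T_1$ paths. Otherwise some set $X$ with $|X|<k$ separates $T$ from $T_1$ in $H'$. Let $A'$ consist of $A$, $X$ and all vertices reachable from $T\setminus X$ in $H'-X$. Then $\partial A'\setminus F\subseteq X$, contradicting (3).

In the first round, these are our $k$ paths. In later rounds they extend our current paths, which lie in $A$ and end in $T$.

Now let $z\in T_1$ be the end of a shortest current path, and append a neighbour $z'\notin A_1$ of $z$. Replace $(F,A,T)$ by
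$$(F+z,\ A_1+z',\ T_1-z+z').$$
During the first $kp$ rounds we have $|\partial A_1|\le\sqrt n$, so $|A_1|+1\le n/2$ by (2). The maximality of $A_1$ shows that (3) is preserved. After $kp$ rounds every path has length at least $p$, and we truncate. ∎

### 3.2 Proof of Proposition 7

Put $N=\lambda^{10}$, $Q=\lceil\log^5\lambda\rceil$ and $\rho=8tQ$.

**Step 1: many frames.** We show that for $m_0\le m\le N$ there are $m$ disjoint $m^4$-frames such that the $i$th rung has length $t$ for $i\le m_0$, and length at most $\log^4 i$ for $i>m_0$. The case $m=m_0$ is the hypothesis.

Given $m$ such frames, let $W$ be the vertex set of their rungs and $S$ their set of ports. Thus $|W|\le m^2$ and $|S|=4m$. Suppose $A\supseteq W\cup S$ satisfies $|A|\le n/2$ and $|\partial A\setminus W|<4m$. Then some leg avoids $\partial A$ and so lies in $A$. This gives $|A|\ge m^4$ and $|\partial A|\le2m^2$, contrary to (1). By Lemma 9, we can therefore replace the legs by disjoint legs on $(m+1)^4$ vertices.

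The enlarged frames occupy a set $W'$ of at most $m^6$ vertices. By (1), every $A$ with $m^7\le|A|\le n/2$ satisfies
$$|\partial A\setminus W'|\ge k:=\lceil m^7/\log^3m\rceil.$$
So Lemma 9 applies to any set of $m^7$ vertices outside $W'$. Apply it once to obtain a path $P$ on $m^7$ vertices in $H-W'$. Apply it again to $V(P)$, with $p=(m+1)^4$.

The comb observation now gives $\lfloor k/4\rfloor$ frames whose rungs are disjoint subpaths of $P$. One of these rungs has length at most $\log^4m$. Adding its frame completes the induction.

From now on, fix $N$ such frames. Each leg has $\lambda^{40}$ vertices, and the rungs have at most $\lambda^{20}$ vertices in total.

**Step 2: a small clique model.** Delete the frames and apply the Plotkin–Rao–Smith theorem with $l=\lambda^5$ and $h=\lambda^{61}$.

In the separator outcome, there is a set $X$ with $|X|\le n/\lambda^4$ such that every component of $H-X$ has order at most $2n/3$. Some union of components then has between $n/4$ and $2n/3$ vertices. Together with $X$, it violates (2).

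So we obtain a $K_h$-model disjoint from the frames. Keeping only short paths from the centre of each branch set to its contacts with the others, we may assume each branch set has at most $\lambda^{68}$ vertices. Keep $\lambda^{60}$ branch sets whose sizes lie in a common interval $[\beta,2\beta)$, and let $K$ be their union. Then $\lambda^{60}\beta\le|K|\le\lambda^{128}$.

Let $U$ contain one vertex from each branch set. For each leg, repeated use of Lemma 8(a) gives $10N$ disjoint paths from that leg to $U$. Each has at most $\lambda^5$ vertices and avoids all rungs. Call these paths *connectors*. Connectors of different legs may intersect.

Let $J_0$ be the vertex set of all frames and connectors, and let $J=J_0\cup K$. Then $|J_0|\le\lambda^{51}$ and $|J|\le\lambda^{129}$.

**Step 3: large trees attached to the model.** Put $M_0=\lfloor n/\lambda^7\rfloor$. For $j=0,\dots,\rho$ we construct $j$ disjoint rooted trees such that:

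- each has depth at most $3\lambda^6$ and between $2^{-j}M_0$ and $M_0$ vertices;
- each meets $J$ only in its root;
- the roots lie in distinct branch sets.

Given $j<\rho$ such trees, Lemma 8(b) gives a tree $T$ with $M_0$ vertices and depth at most $\lambda^6$, disjoint from them and from $J$. Let $W$ consist of $J_0$ and the branch sets that contain roots, so that $|W|\le\lambda^{51}+2\rho\beta$. By Lemma 8(a), $H-W$ has $\lambda^7$ disjoint $K$–$T$ paths on at most $\lambda^5$ vertices each. They avoid the old roots.

Say that one of these paths *spoils* a vertex $v$ of an old tree if it meets the tree path from $v$ to the root. Each vertex is spoiled by at most $3\lambda^6$ paths. So at most $6\lambda^6$ paths spoil more than half of a given tree. Since $6\rho\lambda^6<\lambda^7$, some path spoils at most half of every old tree.

Delete the vertices spoiled by this path. The path together with $T$, rooted at its end in $K$ and pruned to $M_0$ vertices, is the new tree.

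**Step 4: linking.** Let $Z$ consist of the $4N$ ports and the $\rho$ roots, so $|Z|\le5N$. Let $H'$ be $H[J]$ with all rung vertices deleted. We check the Robertson–Seymour condition in $H'$.

Let $|X|<|Z|$. The legs and the branch sets containing roots are $|Z|$ disjoint connected sets, each containing a vertex of $Z$. So $X$ misses one of them. If it misses a leg, then it also misses one of that leg's $10N$ connectors together with the branch set at its end. In either case, some vertex of $Z$ is joined in $H'-X$ to a branch set avoiding $X$, and hence to every such branch set.

Thus $H'$ has a clique model with one vertex of $Z$ in each branch set. Consequently, any disjoint pairs and triples in $Z$ lie in disjoint connected subgraphs of $H'$.

Given disjoint sequences of rung ends, pair the second port of each end with the first port of the next. We obtain disjoint paths that visit the given ends in order and otherwise avoid the rungs. By adding a root to one of the pairs, we also obtain a *stem*: a possibly trivial path from that root to the corresponding stretch of the path.

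Assign the rungs as follows.

- The first $2t+1$ rungs are *dividers* $R_0,\dots,R_{2t}$. They have length $t$.
- There are $2t$ *blocks*, each a sequence of $\lambda^9$ triples of rungs. The middle rung of triple $i$ in block $j$ is rung number $2ti+j+1$. The outer rungs are any unused ones.
- Each block also receives $4Q$ *spare* rungs.

Call one end of each rung upper and the other lower. Construct the following disjoint paths in $H[J]$.

- $P$ visits the upper ends of $R_0$, block 1, $R_1$, block 2, …, $R_{2t}$, in order.
- $P_j$ visits the lower ends of block $j$, in order.
- $P^*$ visits the lower ends of $R_0,\dots,R_{2t}$, in order. Between $R_{j-1}$ and $R_j$ it visits one end of each spare rung of block $j$. In this section it receives $4Q$ disjoint stems, on different stretches.

The $i$th triple of block $j$ is now a switch between $P$ and $P_j$. Let $r_i$ be the length of its middle rung. If $r_i\ne t$, then $5si>m_0$, and so $2r_i\le2\log^4(5si)<i$. Hence the hypothesis of Lemma 6 holds in every block. Also $2r_i\le2\log^4N\le Q$.

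**Step 5: fine adjustment and the residue.** In each block $j$, set aside the first $Q$ switches and split the rest into groups of $3\lambda$. By Lemma 5, each group offers two routes for $P$ whose lengths differ by a positive even number at most $Q$. There are at least $\lambda^8/4$ groups, so $\lambda^7$ of them have the same difference $q_j$. Reroute $P$ along the shorter route in each of these groups.

For each divider, add the positions of its two ends along $P$ and along $P^*$. Two dividers $R_i,R_j$ with $i<j$ give the same sum modulo $2t$. Since both have length $t$, the cycle they form with $P$ and $P^*$ has length divisible by $2t$. This cycle passes through block $j$. Put $q=q_j$.

Let $x$ be a multiple of $2t$ in the required interval. By Lemma 6, we can reroute the first $Q$ switches of block $j$ to obtain a cycle $C$ with
$$|C|\equiv x\pmod q.$$
It lies in $H[J]$. It has $\lambda^7$ independent ways of being lengthened by exactly $q$, none of which affects $P^*$.

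**Step 6: coarse adjustment.** Pair up the $4Q$ stems of block $j$ consecutively along $P^*$.

*Claim.* For any integers $y_1,\dots,y_{2Q}\in[0,x]$, there are disjoint paths $D_1,\dots,D_{2Q}$ with interiors outside $J$, such that $D_i$ joins the roots of the $i$th pair and has length in $[y_i,\,y_i+11\lambda^6]$.

We use the path-growing method of [13]. Put $M_i=\lfloor2^{-\rho}\lambda^{-5i}M_0\rfloor$ for $1\le i\le2Q+1$. Then
$$M_{2Q+1}=n\,2^{-O((\log\log n)^6)}\ge\lambda x.$$
Prune both trees of pair $i$ to $M_i$ vertices, and treat the pairs in order.

For pair $i$ we grow two disjoint paths from its roots, starting with trivial paths. Each path ends at the root of a *current tree*, which has $M_i$ vertices and depth at most $3\lambda^6$. Let $W$ consist of $J$, the trees of later pairs, the paths $D_1,\dots,D_{i-1}$ and the two growing paths. We keep the two current trees disjoint, and they meet $W$ only in their roots. Throughout, $|W|\le4M_{i+1}$, so $M_i\ge\lambda^4(|W|+1)$.

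While the two paths have total length less than $y_i$, do the following.

1. By Lemma 8(b), find a tree $T$ with $M_i$ vertices and depth at most $\lambda^6$, avoiding $W$ and both current trees.
2. By Lemma 8(a), join the union of the current trees to $T$ by a short path in $H-W$.
3. Extend the corresponding growing path through its current tree and along this short path. Its new current tree is $T$, rerooted at the point of arrival.

Each round adds between $1$ and $4\lambda^6$ to the total length. When the process stops, join the two current trees by Lemma 8(a). Completing $D_i$ through them adds at most $7\lambda^6$. This proves the claim.

Replace the arc of $P^*$ between the $i$th pair of stems by those stems and $D_i$. This lengthens $C$ by $\delta_i=|E(D_i)|+e_i$, where $e_i$ does not depend on $D_i$ and $|e_i|\le|J|$.

Put $y=(x-|C|)/q$, and apply the claim with $y_i=y-e_i-11\lambda^6$. These numbers lie in $[0,x]$, since $x\ge\log^{150}n$ and $2\le q\le Q$. Then
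$$y-11\lambda^6\le\delta_i\le y\qquad\text{for all }i.$$

By the Erdős–Ginzburg–Ziv theorem, some $q$ of the $\delta_i$ have sum divisible by $q$. Making these $q$ replacements gives a cycle of length $x-aq$, for an integer $a$ with $0\le a\le11\lambda^6$. Taking the longer route in $a$ of the groups from Step 5 gives length exactly $x$. ∎

## 4. Proofs of Theorems 1–3

**Lemma 10.** Let $0<\varepsilon\le1$. Every graph $G$ has a nonempty vertex set $S$ such that $|\partial_GS|\le\varepsilon|S|/\log(2|S|)$ and $G[S]$ is an $(\varepsilon/8)$-expander.

*Proof.* Put $\varphi(x)=\varepsilon x/\log(2x)$. Let $S$ be a minimal nonempty set with $|\partial_GS|\le\varphi(|S|)$. It exists because $V(G)$ satisfies this inequality. Put $H=G[S]$ and $n=|S|$.

Let $A\subseteq S$ have size $a$, where $1\le a\le3n/4$, and let $X=\partial_HA$. We may assume $X\ne A$. Then $A$ and $B=(S\setminus A)\cup X$ are nonempty proper subsets of $S$. Therefore
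$$\varphi(a)+\varphi(|B|)<|\partial_GA|+|\partial_GB|\le|\partial_GS|+2|X|\le\varphi(n)+2|X|.$$
Since $\varphi(|B|)\ge\varepsilon(n-a)/\log(2n)$ and $\log(n/a)>1/3$, we get
$$2|X|\ge\varepsilon a\Big(\frac1{\log(2a)}-\frac1{\log(2n)}\Big)\ge\frac{\varepsilon a}{4\log^2(2a)}.\qquad∎$$

In the next two proofs we apply Proposition 7 to $H=G[S]$, with $n=|S|$, and take $\ell=n\,2^{-(\log\log n)^7}$. For large $n$ we have $\ell=n^{1-o(1)}$ and $\log^{200}\ell\ge\log^{150}n$.

**Proof of Theorems 1 and 2.** We may assume the following.

> $(*)$ $G$ has minimum degree at least 2, and has no path on $s$ vertices all of degree 2.

For Theorem 1, this holds with $s=1$. For Theorem 2, pass to a minimal nonempty subgraph with $|E|\ge(1+1/s)|V|$. Deleting a vertex of degree at most 1, or a path of $s$ vertices of degree 2, would preserve this inequality.

We need one consequence of $(*)$.

> $(**)$ If $F\subseteq G$ is a forest in which at most $b$ vertices have smaller degree than in $G$, then $|V(F)|\le2sb$.

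Indeed, these $b$ vertices include all leaves and isolated vertices of $F$. So at most $b$ vertices have degree at least 3 in $F$. The remaining vertices have degree 2 in both $F$ and $G$. They form at most $2b$ paths, each on at most $s-1$ vertices.

Apply Lemma 10 with $\varepsilon=1/(7s)$. The graph $H$ is connected by (1). Put $\mu=|E(H)|-n+1$. Applying $(**)$ to a spanning tree of $H$ gives $n\le2s(|\partial_GS|+2\mu)$, so $\mu\ge n/(6s)$.

Thus $H$ has a cycle, $n\ge g$, and $H$ has average degree at least $2+1/(4s)$. The Moore bound gives $n\ge2^{\Omega_s(g)}$. In Theorem 1, $H$ has average degree at least $d(1-1/\log n)$, which gives $n\ge(d-1)^{(1/2-o(1))g}$.

It remains to find the frames. Let $H^\circ$ be the 2-core of $H$, obtained by repeatedly deleting leaves. It is connected and is not a cycle. Its *branch vertices*, those of degree at least 3 in $H^\circ$, divide it into *threads*.

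By $(*)$, a thread of length greater than $s$ has an inner vertex of degree at least 3 in $G$. This vertex either lies in $\partial_GS$, or carries a pendant tree of $H$ with a leaf in $\partial_GS$. So there are at most $|\partial_GS|$ such long threads.

Delete from $H$ one edge of each long thread. If the result were a forest, $(**)$ would give $n\le6s|\partial_GS|<n$. Hence $H^\circ$ has a cycle made of threads of length at most $s$.

Take a subpath of this cycle through $4sm_0$ consecutive branch vertices. From each of them, leave by an edge not on the cycle and walk $m_0^4$ steps in $H^\circ$ without backtracking. Since the girth is large, these walks are disjoint paths that meet the subpath only in their first vertices.

The comb observation gives $sm_0$ disjoint $m_0^4$-frames with rungs of length at most $s$. Some $m_0$ of these rungs have the same length $t$, and Proposition 7 applies. ∎

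**Proof of Theorem 3.** We first show that, in a 3-connected graph, a $2p$-frame with rung length at least 2 yields a $p$-frame with a shorter rung. The new frame lies within distance $p$ of the old one.

Let the rung have ends $u,v$. Since $G-\{u,v\}$ is connected, there is a path $Y$ from an inner vertex $w$ of the rung to a leg, with interior outside the frame. Say this leg is attached to $u$. The new rung runs from $w$ to $v$ and keeps the legs at $v$. One leg at $w$ follows $Y$, and then the longer part of the leg that $Y$ hits. The other follows the old rung to $u$, and then the other leg at $u$. Truncate all four legs to $p$ vertices.

Now apply Lemma 10. The hypothesis gives $n\ge n_1$. Take $m_0$ from Proposition 7, with $\kappa=\varepsilon/8$ and $s=1$. By (1), there is a constant $\sigma$ such that $|\partial_HA|\ge4$ whenever $\sigma\le|A|\le n/2$. Put $p=2^\sigma m_0^4$ and $R=\sigma+2p$.

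The degrees are bounded and $|\partial_GS|\le n/\log n$. So $G$ has $m_0$ disjoint balls of radius $R$ contained in $S$. In each ball, take a path on $\sigma$ vertices starting at the centre. Lemma 9 and the comb observation give a $p$-frame whose rung lies on this path.

Shortening fewer than $\sigma$ times and truncating the legs gives an $m_0^4$-frame with rung length 1 inside the ball. Proposition 7 applies with $t=1$. ∎

## 5. Proof of Theorem 4

Implicit constants in this section depend on $\Delta$, and we may assume $L$ is large. We find $N=\Omega(L^{1/80})$ sets $A_1,\dots,A_N\subseteq[0,L]$, each a 1-set, such that a translate of $A_1+\dots+A_N$ consists of cycle lengths of $G$. Applying Lemma 5 to groups of $\lceil3\log L\rceil$ sets then gives a progression with difference 2 and $\Omega(N/\log L)$ terms.

A *tripod* consists of three paths of positive length, its *arms*, which share their first vertex and are otherwise disjoint. Their last vertices are its *feet*.

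Given a cycle $C$, we order its vertices linearly by deleting one edge. A tripod is *good* if it meets $C$ exactly in its feet $a<b<c$, and its arm to $b$ is a single edge $vb$. The four $a$–$c$ routes
$$a\,b\,v\,c,\qquad a\,v\,b\,c,\qquad a\,b\,c,\qquad a\,v\,c$$
have lengths forming a 1-set. So it suffices to find $N$ disjoint good tripods with disjoint spans $[a,c]$.

Put $M=\lceil L^{1/5}\rceil$.

### Case 1: $G$ has no ladder with $M$ rungs

By the theorems of Menger and Erdős–Szekeres, any two disjoint paths can be separated by a set of at most $M^2$ vertices.

We first find a cycle $C$ on which $\Omega(L/M^2)$ vertices have a neighbour outside $C$. Start with a longest cycle. If fewer than half its vertices have such a neighbour, it has at least $L/4$ chords. In the linear order, each edge is spanned by at most $\Delta M^2$ chords. So $\Omega(L/M^2)$ chords have edge-disjoint spans. Shortcut the cycle along all these chords. Their ends now have neighbours outside the cycle.

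Let $D$ be a large constant. Divide $C$ into $N=\Omega(L/M^4)=\Omega(L^{1/5})$ consecutive arcs, each containing at least $DM^2$ vertices with a neighbour outside $C$. At each division point, separate the earlier part of $C$ from the later part by at most $M^2$ vertices. Let $X$ be the union of these separators, so $|X|\le NM^2$.

For a component $F$ of $G-V(C)-X$, call its neighbours in $V(C)\setminus X$ its *attachments*. They all lie in one arc. Call $F$ *useful* if there is a good tripod whose feet are attachments of $F$ and whose other vertices lie in $F$. Let $x_F$ be the number of vertices of $F$ with a neighbour in $X$.

**Claim.** If $F$ is not useful, it has $O(x_F)$ attachments.

*Proof.* If $F$ has at most two attachments, then $x_F\ge1$ by 3-connectivity. So assume it has at least three. Let $a,c$ be the first and last, and call the others *inner*.

A 2-connected subgraph of $F$ cannot send three independent edges to attachments. Otherwise, join the end in $F$ of the middle edge to the other two ends by internally disjoint paths; this gives a good tripod. A path in $F$ cannot send five independent edges to attachments, since three of them would be in monotone order and would again give a good tripod. Hence:

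> (†) Every 2-connected subgraph of $F$, and every path in $F$, sends $O(1)$ edges to attachments.

Let $F^+$ be $G[V(F)\cup\{a,c\}]$ with the edge $ac$ added, and let $B_0$ be its block containing $ac$. Neither $a$ nor $c$ is a cutvertex of $F^+$. Each vertex of $B_0\cap F$ has internally disjoint paths to $a$ and $c$, so none is adjacent to an inner attachment. Thus $F^+$ has an endblock other than $B_0$.

Let $B$ be any such endblock, with cutvertex $w$. Suppose $B-w$ has no neighbour in $X$. Then its neighbours other than $w$ are inner attachments. By 3-connectivity, there are edges $vb,v'b'$ with $v,v'\in V(B-w)$ and $a<b<b'$, where $v\ne v'$ unless $B-w$ is a single vertex.

Join $v$ to $v'$ and to $w$ in $B$, by paths meeting only at $v$. Continue from $w$ to $a$ through the rest of $F$. This gives a good tripod with feet $a,b,b'$, a contradiction. So $F^+$ has between 1 and $x_F$ endblocks other than $B_0$.

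Consider the chain of blocks after $B_0$ leading to one of these endblocks. In each block choose, if possible, a vertex adjacent to an attachment, other than the cutvertex through which the chain enters that block. A single path in $F$ contains all the chosen vertices. By (†), only $O(1)$ vertices are chosen, and so the chain sends $O(1)$ edges to inner attachments. These at most $x_F$ chains cover all blocks other than $B_0$. ∎

We have $\sum_Fx_F\le\Delta|X|$. So only $O(NM^2)$ vertices of $C$ lie in $X$, have a neighbour in $X$, or are attachments of components that are not useful. The implicit constant here does not depend on $D$.

If $D$ is large, at least $N/2$ arcs therefore contain the attachments of a useful component. The resulting good tripods are disjoint and have disjoint spans, as required.

### Case 2: $G$ has a ladder with $M$ rungs

**Step 1: a cycle and a path.** We find a cycle $C$, a path $P$ disjoint from it, and $m=\Omega(\sqrt M)$ disjoint $C$–$P$ paths.

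Let the rails be $R,R'$, and let $x,y$ be the ends of $R$. The ladder contains $\Omega(\sqrt M)$ disjoint subladders that avoid $x$ and $y$, each with $\Omega(\sqrt M)$ rungs. Take three internally disjoint $x$–$y$ paths in $G$.

Suppose one of the three paths avoids some subladder $Y$. Then that path and $R-V(Y)$ allow us to close $R\cap Y$ into a cycle $C$ using no other vertex of $Y$. Take $P=R'\cap Y$.

Otherwise every subladder meets all three paths. It then contains a path between two of them whose interior avoids all three. At least a third of the subladders join the same two paths. Let $P$ be the interior of one of these two, and let $C$ be the union of the remaining two $x$–$y$ paths.

**Step 2: tripods with an arm of length one.** Let $Q_1,\dots,Q_m$ be disjoint $C$–$P$ paths, and let $K=C\cup P\cup\bigcup Q_i$. A component of $G-V(K)$ is *local* if all its neighbours lie on one $Q_i$. Its *span* is then the shortest subpath of $Q_i$ containing them. An *escape* from an inner vertex of $Q_i$ is a path to $K-V(Q_i)$ with interior outside $K$.

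We follow Tutte's stable-bridge argument. Choose the $Q_i$ to maximise the number of vertices in non-local components, and subject to this, to minimise $|V(K)|$.

Suppose we reroute a subpath of $Q_i$ along a chord or through a local component. Every vertex in a non-local component remains in one. If a bypassed vertex had an escape, then it also enters a non-local component. Hence each $Q_i$ is induced, and no vertex strictly inside a span has an escape.

Suppose there is a local component. Start with its span, and repeatedly add spans that share an edge with the current subpath. The ends of the final subpath separate its nonempty interior from the rest of $K$, contradicting 3-connectivity. So there are no local components, and every inner vertex of every $Q_i$ has an escape.

If at least half of the $Q_i$ are single edges, then $\Omega(\sqrt m)$ of them form a ladder, by Erdős–Szekeres. Consecutive triples of its rungs give the required good tripods.

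Otherwise, for each $Q_i$ that is not an edge, let $a_i\in V(C)$ and $b_i\in V(P)$ be its ends. Let $v_i$ be the neighbour of $a_i$ on $Q_i$, and choose an escape from $v_i$. Draw an arc $i\to j$ if this escape ends at an inner vertex of $Q_j$. This digraph has outdegree at most 1, so it has an independent set $I$ of size at least $m/6$.

Put $K'=C\cup P\cup\bigcup_{i\in I}Q_i$. For $i\in I$, extend the escape along a discarded $Q_j$ if necessary. This gives a path $Y_i$ from $v_i$ to $(C\cup P)-V(Q_i)$ with interior outside $K'$.

We now make the interiors of these paths disjoint. Keep every $Y_i$ that is an edge, and every $Y_i$ that is the only one using its component of $G-V(K')$.

In a component used by $k\ge2$ of the paths, mark their second vertices, with multiplicity. From a rooted spanning tree of the component, repeatedly cut off a minimal descendant subtree with at least two marks. Each such subtree has at most $2\Delta$ marks, so we obtain $\Omega(k)$ disjoint subtrees. Each gives a path from some $v_i$ to another $v_{i'}$. Extend this path by the edge $v_{i'}a_{i'}$, use it as $Y_i$, and discard $i'$. Also discard all indices left without a path.

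We have obtained $\Omega(m)$ tripods $Q_i\cup Y_i$, with feet $a_i\in V(C)$, $b_i\in V(P)$ and $c_i\in V(C\cup P)$. They meet $C\cup P$ and each other only in their feet, and the arm to $a_i$ is an edge. Since degrees are bounded, we can keep $\Omega(m)$ pairwise disjoint ones.

**Step 3: ordering the tripods.** Regard $C$ as a path using its linear order. Keeping half of the tripods, assume that all the $c_i$ lie on the same one of the paths $C,P$. Let $I_i$ be the interval on that path between $c_i$ and the other foot lying on it. Either $\Omega(\sqrt m)$ of these intervals are pairwise disjoint, or $\Omega(\sqrt m)$ of them share a vertex.

*Suppose they are pairwise disjoint.* By Erdős–Szekeres, $\Omega(m^{1/4})$ of the tripods occur in the same order on $C$ and on $P$, after possibly reversing $P$. Split them into consecutive triples $i-1,i,i+1$. Each triple gives a good tripod centred at $v_i$, with middle arm $v_ia_i$:

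- If $c_i\in V(P)$, continue the two arms ending on $P$ outwards along $P$, and then along $Q_{i-1}$ and $Q_{i+1}$ to $C$.
- If $c_i\in V(C)$ and $a_i<c_i$, continue the arm ending at $b_i$ along $P$ and $Q_{i-1}$ to $C$. If $c_i<a_i$, use $Q_{i+1}$ instead.

These good tripods are disjoint and have disjoint spans.

*Suppose they share a vertex.* At most one tripod has this vertex as a foot. At least half of the others have $c_i$ on the same side of it. So there are three disjoint paths $R_1,R_2,R_3$, each containing one foot of each of $\Omega(\sqrt m)$ tripods, with all the $a_i$ on $R_1$. Applying Erdős–Szekeres twice, we keep $\Omega(m^{1/8})$ tripods whose feet occur in the same order on all three paths.

Run two strands along these paths from the first tripod to the last, starting and ending on $R_1$ and $R_2$. At any intermediate tripod, one strand may cross through its centre to the vacant path. The first and last tripods close the two strands into a single cycle.

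Split the intermediate tripods into consecutive triples, and require $R_3$ to be vacant between triples. Fix a triple. Let $f(i,j)$ be the total length used in it when $R_i$ is vacant just before its middle tripod and $R_j$ is vacant just after.

Let the arms of the middle tripod have lengths $\alpha_1=1,\alpha_2,\alpha_3$. Put $w_{ii}=0$, and $w_{ij}=\alpha_i+\alpha_j$ for $i\ne j$. Then $f(i,j)=f_-(i)+w_{ij}+f_+(j)$ for some functions $f_-$ and $f_+$. Consequently
$$f(1,2)+f(3,1)-f(1,1)-f(3,2)=2\alpha_1=2.$$
So the values of $f$ form a 1-set, and the choices in different triples are independent.

This gives $\Omega(m^{1/8})=\Omega(L^{1/80})$ sets as required, and completes the proof of Theorem 4. ∎
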